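\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\Zbar}{\bar{\mathbb{Z}}_p}
\newcommand{\Fbar}{\bar{\mathbb{F}}_p}

\begin{document}

\title{Unbounded ramification and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bQ_p^\tr$ and $\bF_p((t))^\tr$ be the maximal tamely ramified extensions of $\bQ_p$ and $\bF_p((t))$. We prove that Hilbert's tenth problems over these two valued fields are algorithmically equivalent. We also reduce to characteristic $p$ the first-order theory of every tame extension of $\bQ_p$, and the common theory of all $p$-adic fields with a given residue field, with no bound on the ramification. These reductions are unconditional. As an application, Hilbert's tenth problem over $\bQ_p^\tr$ is decidable if varieties over $\bF_p$ admit resolution of singularities. No resolution in mixed characteristic is needed.
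\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Let $p$ be a prime number. By a $p$-adic field we mean a finite extension of $\bQ_p$. For a valued field $K$, we write $\cO_K$ for its valuation ring and $\fm_K$ for the maximal ideal. Let $\cL$ be the language of rings with a predicate for the valuation ring, and let $\cL(c)$ be its expansion by one constant. Hilbert's tenth problem over the valued field $K$ asks for an algorithm deciding the set $\Th_\exists(K)$ of existential $\cL$-sentences true in $K$. Over an extension $F$ of $\bF_p((t))$ we interpret $c$ as $t$, and write $\Th_\exists(F,t)$.

Every single $p$-adic field has a decidable first-order theory, by the work of Ax--Kochen and Ershov (see \cite{AK}, \cite{vdD}). Much less is known when the ramification is unbounded. The decidability of the common theory of all $p$-adic fields, for a fixed $p$, is an open problem which arises in the model theory of adeles (\cite{DM}). Kartas (\cite{Ka2}) showed that their asymptotic theory is undecidable if a cross-section is added to the language. For infinitely ramified tame extensions of $\bQ_p$, such as the maximal one $\bQ_p^\tr$, even Hilbert's tenth problem is open. Kartas (\cite{Ka1}) obtained existential decidability for such fields by assuming log resolution for schemes over discrete valuation rings of mixed characteristic.

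In characteristic $p$, the corresponding problem is that of $\Th_\exists(\bF_q((t)),t)$. Denef and Schoutens (\cite{DS}) proved its decidability assuming resolution of singularities in characteristic $p$. Anscombe, Dittmann and Fehm (\cite{ADF}) weakened the assumption to a consequence of local uniformization, and Dittmann (\cite{Di}) extended their method. Without the constant $t$, the result is unconditional (\cite{AF}).

Two ways of passing between the characteristics are relevant here. The first is that of Krasner and Deligne (\cite{De}). If a $p$-adic field $K$ has residue field $k$ and ramification index $e$, then $\cO_K/(p)\simeq k[t]/(t^e)$. By itself this says nothing about congruences modulo $p^2$. The second is tilting. Kartas (\cite{Ka3}) used it to reduce the theories of fields such as $\bQ_p(p^{1/p^\infty})$ to those of perfect fields of characteristic $p$, and Jahnke and Kartas (\cite{JK}) developed the model theory of perfectoid fields further. It does not apply to $p$-adic fields or to tame extensions of $\bQ_p$, whose completions are never perfectoid.

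In this paper, we show that the Diophantine problems above are equivalent to their counterparts in characteristic $p$. Two sets of sentences are called equivalent if each is the inverse image of the other under a computable map. For a power $q$ of $p$, let $\mathrm{H}_q$ be the set of existential $\cL(c)$-sentences which hold in $(K,\pi)$ for at least one $p$-adic field $K$ with residue field $\bF_q$ and at least one uniformizer $\pi$ of $K$.

\begin{thm}[Theorem \ref{equiv}]\label{mainH10}\leavevmode
\begin{enumerate}
\item $\Th_\exists(\bQ_p^\tr)$ is equivalent to $\Th_\exists(\bF_p((t))^\tr,t)$.
\item $\mathrm{H}_q$ is equivalent to $\Th_\exists(\bF_q((t)),t)$, by maps independent of $q$.
\end{enumerate}
\end{thm}

The passage from characteristic zero to characteristic $p$ works for arbitrary sentences. Recall that the tame algebraic extensions of $\bQ_p$ correspond to those of $\bF_p((t))$ (Subsection \ref{subsectame}).

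\begin{thm}\label{mainfull}
There is an algorithm which attaches to every $\cL$-sentence $\varphi$ three $\cL(c)$-sentences $\varphi^{\mathrm{t}}$, $\varphi^{\mathrm{a}}$ and $\varphi^{\mathrm{aa}}$ with the following properties.
\begin{enumerate}
\item{(Theorem \ref{tametransfer})} Let $K$ be any tame algebraic extension of $\bQ_p$ and $F$ be the corresponding extension of $\bF_p((t))$. Then $\varphi$ holds in $K$ if and only if $\varphi^{\mathrm{t}}$ holds in $(F,t)$. If $\varphi$ is existential, then so is $\varphi^{\mathrm{t}}$.
\item{(Theorem \ref{classtransfer})} For every $q$, the sentence $\varphi$ holds in all ({\it resp.} all but finitely many) $p$-adic fields with residue field $\bF_q$ if and only if $\varphi^{\mathrm{a}}$ ({\it resp.} $\varphi^{\mathrm{aa}}$) holds in $(\bF_q((t)),t)$.
\end{enumerate}
\end{thm}

Wild ramification is allowed in (2). Thus a decision procedure for $(\bF_q((t)),t)$ would decide both the common theory and the asymptotic theory of the $p$-adic fields with residue field $\bF_q$.

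We apply Theorem \ref{mainH10} under the following hypothesis.
\begin{itemize}
\item[$(\mathrm{Res}_p)$] Every integral affine scheme of finite type over $\bF_p$ receives a projective birational morphism from a smooth $\bF_p$-scheme.
\end{itemize}

\begin{thm}[Corollary \ref{decidable}]\label{maindec}
Assume $(\mathrm{Res}_p)$. Then $\Th_\exists(\bQ_p^\tr)$ and $\mathrm{H}_q$ are decidable.
\end{thm}

Theorems \ref{mainH10} and \ref{mainfull} are unconditional, but we do not obtain decidability unconditionally. Perry and Schreieder (\cite{PS}) sketch a proof of resolution when $p$ is large compared with the dimension, and they report in Remark 2 there that an anonymous Lean project contains a proof in every positive characteristic. We have not checked that project and we keep $(\mathrm{Res}_p)$ as a hypothesis. We also do not prove a converse of Theorem \ref{mainfull} for full theories.

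Let us describe the method. Since $K$ has characteristic zero, the truth of a sentence in $K$ depends only on $\cO_K/(p^{n+1})$, where $n$ depends on the sentence but not on $K$. The length of this ring is unbounded, so that it cannot be treated by expanding into digits over the residue field. In the perfectoid case it is a quotient of the ring of truncated Witt vectors of the tilt, and this is the argument of \cite{Ka3}, whose plan we follow. For a $p$-adic field with residue field $k$, Fontaine's map
\[
\theta: W_{n+1}(k[[u]])\to \Zbar/(p^{n+1})
\]
has an image which is larger than $\cO_K/(p^{n+1})$. However, the Teichm\"uller representatives of the elements $u^ia^{p^n}$ are sent into $\cO_K/(p^{n+1})$, and a bounded number of them suffices to write any element of this ring. The kernel of $\theta$ is principal, and as $K$ varies its generators can be taken to run over a single existentially definable set. Hence all the rings $\cO_K/(p^{n+1})$ form one definable family over $k((u))$. For the opposite reduction we use Hensel's lemma and the isomorphism $\cO_K/(p)\simeq k[u]/(u^e)$, treating $e$ as an unknown.

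\section{Lemmas on valued fields of mixed characteristic}

In this section we replace sentences about algebraic extensions of $\bQ_p$ by sentences about their residue rings, uniformly in the field. The first lemma is an effective form of the Ax--Kochen--Ershov principle in mixed characteristic, as used in \cite{Ka3}. We deduce it from the following form of the principle in residue characteristic zero (\cite{Pas}, \cite{vdD}). Two Henselian valued fields of residue characteristic zero, whose residue fields may carry additional structure, are elementarily equivalent if their value groups are and their residue fields, with this structure, are.

\begin{lem}\label{AKE}
From an $\cL$-sentence $\varphi$, one can compute an integer $n\geq 1$ and a sentence $\psi$ in the language of rings such that, for every algebraic extension $K/\bQ_p$,
\[
K\models\varphi \iff \cO_K/(p^{n+1})\models\psi.
\]
\end{lem}
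\begin{proof}
Let $T$ be the theory of Henselian valued fields of mixed characteristic $(0,p)$ such that, for every integer $m\geq 1$ and every $x\neq 0$, there exists $y\neq 0$ with
\[
0\leq v(x)-mv(y)\leq mv(p).
\]
This theory is recursively axiomatized. Every algebraic extension of $\bQ_p$ is a model, since we can take a power of $p$ for $y$.

Let $K$ and $K'$ be models of $T$ such that $\cO_K/(p^n)$ and $\cO_{K'}/(p^n)$ are elementarily equivalent for every $n$. We claim that $K$ and $K'$ are elementarily equivalent. The inverse systems $(\cO_K/(p^n))_n$ and $(\cO_{K'}/(p^n))_n$ are elementarily equivalent as many-sorted structures, because a sentence involves finitely many sorts and these are definable quotients of the last of them. By the Keisler--Shelah theorem, we may pass to ultrapowers and assume that the two systems are isomorphic. After a further ultrapower, we may also assume that $K$ and $K'$ are $\aleph_1$-saturated.

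The valuation ring $\cO_K[1/p]$ is Henselian, with maximal ideal $\mathfrak{p}=\bigcap_n p^n\cO_K$ and residue characteristic zero. Its value group is non-trivial by saturation and divisible by the axioms of $T$. Its residue field carries the valuation ring $\cO_K/\mathfrak{p}$, whose inverse image is $\cO_K$. Saturation also shows that
\[
\cO_K/\mathfrak{p}\to\varprojlim_n \cO_K/(p^n)
\]
is an isomorphism. The same holds for $K'$. Thus the two residue fields are isomorphic as valued fields, and the claim follows from the principle recalled above.

By the claim and the compactness theorem, $\varphi$ is equivalent modulo $T$ to a Boolean combination of sentences about the rings $\cO_K/(p^n)$, and hence to one sentence about one of them. We find it by enumerating the consequences of $T$.
\end{proof}

For existential sentences we need a more precise statement. We begin with a version of Newton's method, in the manner of Elkik (\cite{El}).

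\begin{lem}\label{Newton}
Let $f=(f_1,\ldots,f_r)$ be polynomials in $\bZ[X]=\bZ[X_1,\ldots,X_m]$ such that $\bQ[X]/(f)$ is smooth over $\bQ$. One can compute an integer $b\geq 0$ with the following property. If $K$ is a $p$-adic field, $l>b$ and $x\in\cO_K^m$ satisfies $f(x)\equiv 0\bmod p^l$, then there exists $x'\in \cO_K^m$ with $f(x')=0$ and $x'\equiv x\bmod p^{l-b}$.
\end{lem}
\begin{proof}
Let $I$ be the ideal of $\bZ[X]$ generated by $f$. By smoothness, the map $\bQ[X]/I_\bQ^2\to\bQ[X]/I_\bQ$ has a section. Thus there exists $h=(h_1,\ldots,h_m)$ with $h_i\in I_\bQ$ and $f_j(X+h)\in I_\bQ^2$. Choose $b$ with $p^bh_i\in I$ and $p^bf_j(X+h)\in I^2$ for all $i,j$. Such $h$ and $b$ can be found by exhaustive search. Then $x_1=x+h(x)$ satisfies
\[
x_1\equiv x\bmod p^{l-b},\qquad f(x_1)\equiv 0\bmod p^{2l-b}.
\]
Since $2l-b>l$, the iteration converges to the required point.
\end{proof}

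By a \emph{system} over a local ring we mean a finite set of polynomial equations with integer coefficients in some unknowns and in $c$, together with the condition that certain unknowns lie in the maximal ideal.

\begin{lem}\label{exred}
From an existential $\cL(c)$-sentence $\varphi$, one can compute an integer $n\geq 1$ and finitely many systems with the following property. Let $K/\bQ_p$ be an algebraic extension and $\Pi\subseteq\cO_K$ be a subset with $\Pi+p^2\cO_K=\Pi$. Then $\varphi$ holds in $(K,\pi)$ for some $\pi\in\Pi$ if and only if one of the systems has a solution in $\cO_K/(p^{n+1})$ with $c$ in the image of $\Pi$.
\end{lem}
\begin{proof}
The condition $g\neq 0$ means $gy=1$ for some $y$, and $g\notin\cO_K$ means $gy=1$ for some $y\in\fm_K$. Adding variables and treating disjuncts separately, we may therefore assume that the first statement has the following form. A given affine $\bQ$-scheme $V$ has a $K$-point whose coordinates satisfy
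\begin{equation}\label{conds}
x_1\in\Pi,\qquad x_i\in\cO_K\ (1\leq i\leq a),\qquad x_i\in\fm_K\ (i\in J),
\end{equation}
where $J\subseteq\{1,\ldots,a\}$. By stratifying $V_{\mathrm{red}}$, we may assume that $V$ is smooth and irreducible.

By Hironaka's theorem (\cite{Hi}), $V$ is a dense open subscheme of a smooth projective $\bQ$-variety $Y$ on which $x_1,\ldots,x_a$ extend to morphisms to $\bP^1$. Such a variety can be found by exhaustive search. The conditions (\ref{conds}) define an open subset of $Y(K)$. If it is non-empty, then it meets $V(K)$, by the implicit function theorem over a $p$-adic subfield of $K$. So we may replace $V$ by $Y$.

Embed $Y$ into $\bP^N\times(\bP^1)^a$, using $x_1,\ldots,x_a$ for the last factors. A point satisfying (\ref{conds}) has integral coordinates in one of the $N+1$ standard charts $\bA^N\times\bA^a$. On each chart, choose generators with integer coefficients of the ideal of $Y$. We take as our system these equations, the equation $x_1=c$, and the condition that $x_i$ is in the maximal ideal for $i\in J$. Choose $n$ so that $n+1\geq b+2$ for each of the integers $b$ of Lemma \ref{Newton}. Then a solution modulo $p^{n+1}$ is congruent modulo $p^2$ to an exact solution, which still satisfies (\ref{conds}). The converse is clear.
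\end{proof}

\section{Comparison of residue rings with Witt vectors in characteristic $p$}

In this section we fix an integer $n\geq 1$ and put $P=p^n$. For a ring $A$, we write $W_{n+1}(A)$ for the ring of Witt vectors $x=(x_0,\ldots,x_n)$, and $[a]$ for the Teichm\"uller representative of $a\in A$. We let $\Zbar$ denote the ring of integers of an algebraic closure of $\bQ_p$.

\subsection{Fontaine's map}\label{subsectheta}

Let $K$ be a $p$-adic field with residue field $k$, ramification index $e$ and uniformizer $\pi$. Choose a compatible system of roots $\pi^{1/p^j}\in\Zbar$. Consider the perfect valuation ring $R=\bigcup_j k[[u^{1/p^j}]]$ and the ring homomorphism
\[
\rho:R\to\Zbar/(p),\qquad \sum_\gamma a_\gamma u^\gamma\mapsto\sum_\gamma[a_\gamma]\pi^\gamma.
\]
The sum on the right is finite modulo $p$. Looking at its first term, we see that $\Ker(\rho)=u^eR$. Moreover, $\rho$ induces an isomorphism
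\begin{equation}\label{close}
k[[u]]/(u^e)\simeq\cO_K/(p).
\end{equation}

The Witt polynomial $\sum_{j=0}^n p^jy_j^{p^{n-j}}$ induces a ring homomorphism
\[
W_{n+1}(\Zbar/(p))\to\Zbar/(p^{n+1}).
\]
Composing it with the map induced by $a\mapsto\rho(a^{1/P})$, we obtain a ring homomorphism
\[
\theta=\theta_{K,\pi}:W_{n+1}(R)\to\Zbar/(p^{n+1}),
\]
which is a truncation of the map of \cite{Fo}. It satisfies
\begin{equation}\label{thetamodp}
\theta(x)\bmod p=\rho(x_0),
\end{equation}
and $\theta([a^P])$ is the $P$-th power of any lift of $\rho(a)$. In particular, if $a\in k[[u]]$ and $\tilde{a}\in W(k)[[u]]$ is any lift of $a$, then
\begin{equation}\label{thetamonomial}
\theta([u^ia^P])=\pi^i\,\tilde{a}(\pi)^P
\end{equation}
for every integer $i\geq 0$.

\begin{lem}\label{kernel}
Let $\xi\in W_{n+1}(k[[u]])$ be an element such that $\theta(\xi)=0$ and $\xi_0$ has $u$-adic valuation $e$. Then the kernel of $\theta$ on $W_{n+1}(k[[u]])$ is generated by $\xi$.
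\end{lem}
\begin{proof}
Let $x$ be in this kernel. We show by induction on $j\leq n+1$ that $x=\xi g+p^jy$ with $g,y\in W_{n+1}(R)$. This is clear for $j=0$. Suppose that it holds for some $j\leq n$. Then $p^j\theta(y)=0$, and so $\theta(y)\equiv 0\bmod p$. By (\ref{thetamodp}), we have $y_0=\xi_0a$ for some $a\in R$. Since $R$ is perfect, $y-\xi[a]$ is divisible by $p$. This proves the assertion for $j+1$.

For $j=n+1$ we obtain $x=\xi g$. Now $\xi$ is a unit of $W_{n+1}(k((u)))$, as $\xi_0\neq 0$. Hence the components of $g=\xi^{-1}x$ lie in $k((u))\cap R=k[[u]]$.
\end{proof}

\subsection{A definable set of representatives}

The following definition is modelled on Teichm\"uller's construction of Cohen rings from $p$-power powers and a $p$-basis (\cite{Te}).

\begin{dfn}\label{defD}
Let $F$ be a valued field of characteristic $p$ and $t\in F^\times$. We put
\[
M(F,t)=\{t^ia^P\mid 0\leq i<P,\ a\in F\}\cap\cO_F.
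\]
We define $D(F,t)\subseteq W_{n+1}(\cO_F)$ to be the set of elements of the form
\[
\sum_{j=0}^n\sum_{l=1}^P p^j[m_{j,l}],\qquad m_{j,l}\in M(F,t).
\]
\end{dfn}

Addition and multiplication of Witt vectors are given by computable polynomials. Thus $D(F,t)\subseteq F^{n+1}$ is defined by an existential $\cL(c)$-formula which can be computed from $n$ and is independent of $(F,t)$.

Suppose that $F=k((u))$ with $k$ finite, and that $t=\lambda u^N$ with $\lambda\in k^\times$ and $p\nmid N$. Then $t$ and $u$ generate the same subgroup of $F^\times/(F^\times)^P$, and we have
\begin{equation}\label{Mindep}
M(F,t)=M(F,u)=\{u^ia^P\mid 0\leq i<P,\ a\in k[[u]]\}.
\end{equation}

\begin{lem}\label{image}
With the notation of Subsection \ref{subsectheta}, we have
\[
\theta(D(k((u)),u))=\cO_K/(p^{n+1}).
\]
For $x\in D(k((u)),u)$, the element $\theta(x)$ lies in the maximal ideal if and only if $x_0\in uk[[u]]$.
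\end{lem}
\begin{proof}
The left-hand side is contained in the right-hand side by (\ref{thetamonomial}). Conversely, take $y\in\cO_K$. By (\ref{close}), there exists $a\in k[[u]]$ with $\rho(a)=y\bmod p$. Since $k$ is perfect, we can write $a=\sum_{i=0}^{P-1}u^ia_i^P$ with $a_i\in k[[u]]$. By (\ref{thetamodp}) and (\ref{thetamonomial}),
\[
y\equiv\theta\Bigl(\sum_{i=0}^{P-1}[u^ia_i^P]\Bigr)+py'\bmod p^{n+1}
\]
for some $y'\in\cO_K$. We repeat this with $y'$, and after $n+1$ steps we obtain the required expression. The last assertion follows from (\ref{thetamodp}).
\end{proof}

\subsection{Distinguished elements}

Next we describe the elements $\xi$ which occur when $(K,\pi)$ varies. Let $k$ be a finite field.

\begin{dfn}
An element $\xi\in W_{n+1}(k[[u]])$ is called \emph{distinguished} if $\xi=[m]-pU$, where $m\in M(k((u)),u)$ is neither zero nor a unit, and $U\in D(k((u)),u)$ is an element such that $U_0$ is a unit.
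\end{dfn}

Note that $\xi_0=m$. The set of distinguished elements is defined by an existential $\cL(c)$-formula which is independent of $k$.

\begin{prop}\label{distinguished}\leavevmode
\begin{enumerate}
\item Let $K$ be a $p$-adic field with residue field $k$, ramification index $e$ and uniformizer $\pi$. Then there exists a distinguished element $\xi$ such that $\theta_{K,\pi}(\xi)=0$ and $\xi_0$ has valuation $e$.
\item Let $\xi$ be a distinguished element and $e$ be the valuation of $\xi_0$. Then there exist a $p$-adic field $K$ with residue field $k$ and ramification index $e$, and a uniformizer $\pi$ of $K$, such that $\theta_{K,\pi}(\xi)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
For the first assertion, use Lemma \ref{image} to find $U\in D(k((u)),u)$ with $\theta(U)=\pi^e/p$. Then $U_0$ is a unit, and $\xi=[u^e]-pU$ has the required properties.

For the second assertion, write $\xi=[m]-p\sum_{j,l}p^j[m_{j,l}]$. Each of the elements $m$ and $m_{j,l}$ is of the form $u^ia^P$ as in (\ref{Mindep}). We lift it to $u^i\tilde{a}^P\in W(k)[[u]]$, where $\tilde{a}$ is obtained from $a$ by taking Teichm\"uller representatives of the coefficients. Denote these lifts by $\tilde{m}$ and $\tilde{m}_{j,l}$, and put
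\[
E=\tilde{m}-p\sum_{j,l}p^j\tilde{m}_{j,l}\in W(k)[[u]].
\]
The reduction of $E$ modulo $p$ is $m$, which has valuation $e\geq 1$. We have $\tilde{m}(0)=0$. The series $\sum_{j,l}p^j\tilde{m}_{j,l}$ reduces to $U_0$, and so it is a unit. Thus $E(0)$ has $p$-adic valuation one. By the Weierstrass preparation theorem, $E$ is the product of a unit and an Eisenstein polynomial of degree $e$. Let $\pi$ be a root of this polynomial and put $K=W(k)[1/p](\pi)$. Then (\ref{thetamonomial}) gives $\theta_{K,\pi}(\xi)=E(\pi)=0$.
\end{proof}

\section{Transfer of first-order sentences}

\subsection{Translation of formulas}

Let $\psi$ be a sentence in the language of rings with a constant $c$ and a predicate for the maximal ideal. Introducing new variables, we may assume that the predicate is applied to variables only. For $n\geq 1$, we define an $\cL(c)$-formula $\psi^{(n)}(\xi)$, with free variables $\xi=(\xi_0,\ldots,\xi_n)$, by prescribing its meaning in a pair $(F,t)$ as in Definition \ref{defD}.
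\begin{itemize}
\item Each variable of $\psi$ ranges over $D(F,t)$, and $c$ is replaced by $[t]$.
\item Each polynomial equation $g=0$ is replaced by $g\in\xi W_{n+1}(\cO_F)$, where $g$ is evaluated in $W_{n+1}(\cO_F)$.
\item The condition that $x$ lies in the maximal ideal is replaced by $x_0\in\fm_F$.
\end{itemize}
This formula is computable from $\psi$ and $n$. If $\psi$ says that one of finitely many systems has a solution, then $\psi^{(n)}$ is existential.

\begin{lem}\label{translate}
Let $K/\bQ_p$ be an algebraic extension, and let $\theta:W_{n+1}(\cO_F)\to\Zbar/(p^{n+1})$ be a ring homomorphism with kernel $(\xi)$. Suppose that $\theta$ maps $D(F,t)$ onto $\cO_K/(p^{n+1})$, that $\theta([t])$ lies in this ring, and that for $x\in D(F,t)$ the element $\theta(x)$ is a non-unit exactly when $x_0\in\fm_F$. Then
\[
(\cO_K/(p^{n+1}),\theta([t]))\models\psi\iff(F,t)\models\psi^{(n)}(\xi).
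\]
\end{lem}
\begin{proof}
The corresponding equivalence for atomic formulas with parameters in $D(F,t)$ holds by assumption. It extends to all formulas by induction, the surjectivity taking care of the quantifiers.
\end{proof}

\subsection{The class of $p$-adic fields}

\begin{thm}\label{classtransfer}\leavevmode
\begin{enumerate}
\item From an $\cL$-sentence $\varphi$, one can compute $\cL(c)$-sentences $\varphi^{\mathrm{a}}$ and $\varphi^{\mathrm{aa}}$ with the following property. For every $q$, the sentence $\varphi$ holds in all ({\it resp.} all but finitely many) $p$-adic fields with residue field $\bF_q$ if and only if $\varphi^{\mathrm{a}}$ ({\it resp.} $\varphi^{\mathrm{aa}}$) holds in $(\bF_q((t)),t)$.
\item From an existential $\cL(c)$-sentence $\varphi$, one can compute an existential $\cL(c)$-sentence $\varphi'$ such that, for every $q$, we have $\varphi\in\mathrm{H}_q$ if and only if $\varphi'$ holds in $(\bF_q((t)),t)$.
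\end{enumerate}
\end{thm}
\begin{proof}
We take $u=t$. Let us say that a pair $(K,\pi)$ with residue field $\bF_q$ and a distinguished element $\xi$ are related if $\theta_{K,\pi}(\xi)=0$ and the valuation of $\xi_0$ is the ramification index of $K$. By Proposition \ref{distinguished}, every pair is related to some $\xi$ and every $\xi$ is related to some pair. When they are related, Lemma \ref{translate} applies by Lemmas \ref{kernel} and \ref{image}, and $\theta_{K,\pi}([t])=\pi$.

For (1), let $n$ and $\psi$ be given by Lemma \ref{AKE}. Let $\varphi^{\mathrm{a}}$ say that $\psi^{(n)}(\xi)$ holds for every distinguished $\xi$. Let $\varphi^{\mathrm{aa}}$ say that there exists $b\neq 0$ such that $\psi^{(n)}(\xi)$ holds for every distinguished $\xi$ with $\xi_0/b$ in the valuation ring. These sentences have the required property, since only finitely many $p$-adic fields have a given residue field and a given ramification index.

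For (2), apply Lemma \ref{exred}, taking for $\Pi$ the set of uniformizers of $K$. Let $\psi$ say that one of the resulting systems has a solution. Then we let $\varphi'$ say that $\psi^{(n)}(\xi)$ holds for some distinguished $\xi$.
\end{proof}

\subsection{Tame extensions}\label{subsectame}

Fix compatible systems of powers $p^\gamma$ and $t^\gamma$ for $\gamma\in\bQ$, and identify the residue fields of $\bQ_p^\tr$ and $\bF_p((t))^\tr$ with $\Fbar$. The Galois groups of these two fields over $\bQ_p$ and $\bF_p((t))$ are then isomorphic. Corresponding elements act in the same way on $\Fbar$, and for $p\nmid N$ they multiply $p^{1/N}$ and $t^{1/N}$ by $[\zeta]$ and $\zeta$, for the same root of unity $\zeta\in\Fbar$. This gives an inclusion-preserving bijection between the tame algebraic extensions on the two sides. Every finite tame extension of $\bF_p((t))$ has the form
\begin{equation}\label{tamefinite}
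F=k((u)),\qquad u=\lambda t^{1/N},
\end{equation}
with $p\nmid N$, $\lambda\in\Fbar^\times$ and $\lambda^N\in k$. The corresponding $p$-adic field has residue field $k$, ramification index $N$ and uniformizer $\pi=[\lambda]p^{1/N}$.

\begin{thm}\label{tametransfer}
From an $\cL$-sentence $\varphi$, one can compute an $\cL(c)$-sentence $\varphi^{\mathrm{t}}$ such that
\[
K\models\varphi\iff(F,t)\models\varphi^{\mathrm{t}}
\]
for all corresponding tame algebraic extensions $K/\bQ_p$ and $F/\bF_p((t))$. If $\varphi$ is existential, then so is $\varphi^{\mathrm{t}}$.
\end{thm}
\begin{proof}
We first check the assumptions of Lemma \ref{translate} for $\xi=[t]-p$ and any $n\geq 1$. Suppose that $F$ is as in (\ref{tamefinite}), and choose
\[
\pi^{1/p^j}=[\lambda^{1/p^j}]\,p^{1/(Np^j)}.
\]
Then $\rho$ is given by $\sum a_\gamma t^\gamma\mapsto\sum[a_\gamma]p^\gamma$. Hence $\theta([t])=p$ and $\theta(\xi)=0$. The $u$-adic valuation of $\xi_0=t$ is $N$. So the assumptions hold by Lemma \ref{kernel}, Lemma \ref{image} and (\ref{Mindep}).

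The above formula for $\rho$ shows that the maps $\theta$ are compatible as $F$ grows. If $F$ is infinite over $\bF_p((t))$, then $W_{n+1}(\cO_F)$, its ideal $(\xi)$, the set $D(F,t)$ and the ring $\cO_K/(p^{n+1})$ are the unions of the same objects for the finite subextensions. Thus the assumptions hold in general.

Now put $\varphi^{\mathrm{t}}=\psi^{(n)}([t]-p)$, with $n$ and $\psi$ given by Lemma \ref{AKE}. When $\varphi$ is existential, we use instead Lemma \ref{exred} with $\Pi=\cO_K$, and regard $c$ as one more unknown of the systems.
\end{proof}

\section{An equivalence of Diophantine problems}

\subsection{Approximate solutions in characteristic $p$}

For the opposite reduction, we cannot use resolution as in Lemma \ref{exred}. It is enough to pass to smooth points.

\begin{dfn}
A \emph{Hensel datum} is a triple $(f,\delta,J)$ of the following kind. The first entry is a tuple $f=(f_1,\ldots,f_r)$ in $\bF_p[T,X_1,\ldots,X_m]$. The polynomial $\delta$ is a multiple of an $r\times r$ minor of the matrix $(\partial f_j/\partial X_i)$, and $J$ is a subset of $\{1,\ldots,m\}$. Let $F$ be a valued field of characteristic $p$ and $0\neq\tau\in\fm_F$. Consider $x\in\cO_F^m$ with $\delta(\tau,x)\neq 0$ and $x_i\in\fm_F$ for all $i\in J$. We call $x$ a \emph{solution} in $(F,\tau)$ if $f(\tau,x)=0$, and an \emph{approximate solution} if
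\[
f(\tau,x)\equiv 0\bmod \tau\,\delta(\tau,x)^2.
\]
\end{dfn}

\begin{lem}\label{Henseldata}
From an existential $\cL(c)$-sentence $\varphi$, one can compute finitely many Hensel data with the following property. Let $F=k((u))$ with $k$ perfect of characteristic $p$, and let $\tau\in\fm_F$ be a non-zero element whose valuation is prime to $p$. Then the following are equivalent.
\begin{enumerate}
\item The sentence $\varphi$ holds in $(F,\tau)$.
\item One of the data has a solution in $(F,\tau)$.
\item One of the data has an approximate solution in $(F,\tau)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $x$ is an approximate solution, then Hensel's lemma gives a zero $x'$ of $f(\tau,X)$ with $x'\equiv x\bmod\tau\delta(\tau,x)$. This congruence shows that $x'$ is a solution. Thus (2) and (3) are equivalent for any data.

As in the proof of Lemma \ref{exred}, we may assume that $\varphi$ asks for an $F$-point of an affine $\bF_p$-scheme $V$ at which a coordinate $T$ takes the value $\tau$, and certain other coordinates lie in $\cO_F$ or in $\fm_F$. Since $\bF_p$ is perfect, we can stratify $V_{\mathrm{red}}$ and assume that $V$ is smooth over $\bF_p$. The pull-back of $dT$ by such a point is $d\tau\in\Omega_{F/\bF_p}$, which is non-zero because $d\tau/du\neq 0$. Hence the point lies in the open subscheme where $T:V\to\bA^1$ is smooth.

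Cover this subscheme by finitely many affine open subsets and add variables. In this way we may assume that $V$ is defined by $r$ equations in $T$ and $X$, that an $r\times r$ minor of their Jacobian matrix with respect to $X$ is invertible on $V$, and that the constrained functions are among the $X_i$.

Write the unconstrained coordinates as $X_i=Y_i/w$, where $Y_i$ and $w\neq 0$ are new unknowns in $\cO_F$, and multiply the equations by powers of $w$ to clear denominators. The corresponding minor of the new equations is the old one multiplied by an integral power of $w$. We take its product with $w$ as $\delta$. Then (1) and (2) are equivalent. All these operations are effective.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{equiv}\leavevmode
\begin{enumerate}
\item $\Th_\exists(\bQ_p^\tr)$ is equivalent to $\Th_\exists(\bF_p((t))^\tr,t)$.
\item $\mathrm{H}_q$ is equivalent to $\Th_\exists(\bF_q((t)),t)$, by maps independent of $q$.
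\end{enumerate}
\end{thm}
\begin{proof}
The reductions to characteristic $p$ are given by Theorem \ref{tametransfer} and Theorem \ref{classtransfer} (2).

For the converse, let $\varphi$ be an existential $\cL(c)$-sentence. For each of the data $(f,\delta,J)$ of Lemma \ref{Henseldata}, choose lifts $\tilde{f}$ and $\tilde{\delta}$ with integer coefficients. Let $\Phi(\tau)$ be the existential formula which, in a valued field $K$ of mixed characteristic, says the following. We have $\tau\in\fm_K$, and for one of the data there exists $x\in\cO_K^m$ with $x_i\in\fm_K$ for $i\in J$ and
\begin{equation}\label{Phi}
\tilde{f}(\tau,x)\equiv 0\bmod\tau\,\tilde{\delta}(\tau,x)^2,\qquad p\equiv 0\bmod\tau^2\,\tilde{\delta}(\tau,x)^2.
\end{equation}
Let $K$ be a $p$-adic field with residue field $k$ and ramification index $e$, and normalize its valuation $v$ so that $v(p)=e$. The second condition of (\ref{Phi}) implies that $\tau\tilde{\delta}(\tau,x)^2$ has valuation less than $e$. Hence the isomorphism (\ref{close}) preserves the valuations of $\tau$ and $\tilde{\delta}(\tau,x)$, as well as the first congruence. With Lemma \ref{Henseldata}, this gives two statements.
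\begin{itemize}
\item[(a)] If $\Phi(\tau)$ holds in $K$ and $p\nmid v(\tau)$, then $\varphi$ holds in $(k((u)),\tau')$, where $\tau'\in k[[u]]$ is any element corresponding to $\tau$ under (\ref{close}).
\item[(b)] If $\varphi$ holds in $(k((u)),u^N)$ with $N\geq 1$ prime to $p$, then $\Phi(\pi^N)$ holds in $K$ for any uniformizer $\pi$, provided that $e$ is sufficiently large.
\end{itemize}
Taking $\tau=\pi$ and $N=1$, we see that $\varphi$ holds in $(\bF_q((t)),t)$ if and only if $\Phi(c)\in\mathrm{H}_q$. This proves (2).

For (1), we claim that $\varphi$ holds in $(\bF_p((t))^\tr,t)$ if and only if the sentence $\exists s\,\Phi(ps^p)$ holds in $\bQ_p^\tr$. Suppose the latter. Then $\Phi(\tau)$ holds in a finite tame extension $K/\bQ_p$ for some $\tau=ps^p$ with $s\in K^\times$. The integer $v(\tau)$ is positive and congruent to $e$ modulo $p$, and so it is prime to $p$. By (a), $\varphi$ holds in $(k((u)),\tau')$, where $\tau'$ has valuation $v(\tau)$. The extension $k((u))/\bF_p((\tau'))$ is finite and tame. Therefore $k((u))$ embeds into $\bF_p((t))^\tr$ as a valued field with $\tau'\mapsto t$, and $\varphi$ holds there.

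Conversely, suppose that $\varphi$ holds in $(\bF_p((t))^\tr,t)$. Then it holds in $(k((u)),u^N)$ for some finite field $k$ and some $N$ prime to $p$. Choose a sufficiently large $e\equiv N\bmod p$, and put $\pi=p^{1/e}$ and $K=W(k)[1/p](\pi)$. Then $K\subseteq\bQ_p^\tr$, and $\Phi(\pi^N)$ holds in $K$ by (b). Since $\pi^N=ps^p$ for $s=\pi^{(N-e)/p}$, the claim follows.
\end{proof}

\section{An application to decidability}

The following proposition is essentially the theorem of Denef and Schoutens (\cite{DS}; see also \cite{ADF}). We include a proof in order to make clear that $(\mathrm{Res}_p)$ is all that is needed.

\begin{prop}\label{DS}
Assume $(\mathrm{Res}_p)$. Let $k$ be a finite field of characteristic $p$ or $\Fbar$. Then $\Th_\exists(k((t)),t)$ is decidable.
\end{prop}
\begin{proof}
By Lemma \ref{Henseldata}, we have to decide whether a Hensel datum $(f,\delta,J)$ has a solution in $(k((t)),t)$. The subscheme of $\bA^{1+m}_{\bF_p}$ defined by $f=0$ and $\delta\neq 0$ is smooth over the $T$-line. We treat each of its irreducible components $S$ separately. Let $Z$ be the closure of $S$, with the reduced structure. By $(\mathrm{Res}_p)$, an exhaustive search finds a projective birational morphism $\nu:Z'\to Z$ with $Z'$ smooth and irreducible. We claim that there is a solution lying on $S$ if and only if $Z'$ has a $k$-point $z$ at which
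\[
T=0,\qquad X_i=0\ (i\in J),\qquad dT\neq 0.
\]
The latter condition is decidable.

Suppose that there is a solution on $S$. By the implicit function theorem, we can move it into the open subset over which $\nu$ is an isomorphism. By properness, it lifts to a $k[[t]]$-point of $Z'$ with $T=t$. Its reduction $z$ satisfies the conditions, since $dt\neq 0$ at $t=0$.

Conversely, given $z$, the morphism $T:Z'\to\bA^1$ is smooth at $z$. Hence the $k[[t]]$-points with $T=t$ which reduce to $z$ form a non-empty open set of smooth $k((t))$-points of the fiber $T=t$. The complement of $\nu^{-1}(S)$ is nowhere dense in this fiber, and so one of these points maps into $S$. Its image is a solution.
\end{proof}

\begin{cor}\label{decidable}
Assume $(\mathrm{Res}_p)$. Then $\Th_\exists(\bQ_p^\tr)$ and $\mathrm{H}_q$ are decidable.
\end{cor}
\begin{proof}
For $\mathrm{H}_q$, this follows from Theorem \ref{equiv} (2) and Proposition \ref{DS}. For $\bQ_p^\tr$, by Theorem \ref{equiv} (1) and the same proposition, it suffices to reduce $\Th_\exists(\bF_p((t))^\tr,t)$ to $\Th_\exists(\Fbar((u)),u)$. We claim that an existential sentence $\varphi$ holds in $(\bF_p((t))^\tr,t)$ if and only if there exists a non-zero $s\in\Fbar[[u]]$ such that $\varphi$ holds in $(\Fbar((u)),us^p)$.

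If $\varphi$ holds in $(\bF_p((t))^\tr,t)$, then it holds in $(k((u)),u^N)$ for some finite $k$ and some $N$ prime to $p$. Replacing $N$ by a multiple, we may assume $N\equiv 1\bmod p$, and then we take $s=u^{(N-1)/p}$.

Conversely, given $s$, one of the data of Lemma \ref{Henseldata} has a solution $x$ in $(\Fbar((u)),us^p)$. Truncate $s$ and $x$ at a sufficiently high order, and let $s'$ be the truncation of $s$. We obtain an approximate solution in $(k((u)),\tau')$, where $k$ is finite and $\tau'=us'^p$. By Lemma \ref{Henseldata}, $\varphi$ holds in $(k((u)),\tau')$. The valuation of $\tau'$ is positive and prime to $p$, and we conclude as in the proof of Theorem \ref{equiv}.
\end{proof}

\end{document}
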